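\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ddt}{\frac{{\rm d}}{{\rm d}t}}
\newcommand{\la}{\lessapprox}
\renewcommand{\div}{\mathop{\mathrm{div}}}
\newcommand{\curl}{\mathop{\mathrm{curl}}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\QED}{\mbox{}\hfill$\Box$}

\begin{document}

\title{Long-time motion of a rigid body in a two-dimensional
viscous flow with arbitrary circulation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a rigid body of arbitrary shape which moves freely in a viscous
incompressible fluid filling the rest of the plane. The initial vorticity is
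localized, but neither its size nor its total circulation $\alpha$ is
restricted. We determine the trajectory of the body up to an error that
vanishes as $t\to\infty$. If $\alpha=0$, the displacement is
$(8\pi)^{-1}I\log t$ plus a constant, where $I$ is the total impulse, and the
orientation has a limit. If $\alpha\neq0$, the body stays in a bounded region.
It ends up turning rigidly, through the angle $(8\pi)^{-1}\alpha\log t$, about
an explicit point, and the fluid converges to the Oseen vortex centered at
that point. The proof starts from the logarithmic energy estimate of Gallay
and Maekawa.
\end{abstract}

\section{Introduction}\label{sec1}

Let $S_0\subset\R^2$ be the closure of a smooth, bounded, simply connected
domain with centroid at the origin. A homogeneous solid of density
$\rho_S>0$, mass $M=\rho_S|S_0|$ and moment of inertia $J$ occupies at time
$t$ the set $S(t)=h(t)+\RR_{\vartheta(t)}S_0$, where $\RR_\vartheta$ is the
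rotation of angle $\vartheta$, and $h(0)=0$, $\vartheta(0)=0$. It is surrounded
by an incompressible fluid of unit density and viscosity. The Navier-Stokes
equations and Newton's laws read
\begin{equation}\label{FS}
 \left\{\begin{array}{ll}
 \partial_tu+(u\cdot\nabla)u=\Delta u-\nabla p~,\quad \div u=0~,
 &x\notin S(t)~,\\[1mm]
 u=h'+\vartheta'(x-h)^\perp~,&x\in\partial S(t)~,\\[1mm]
 Mh''=\int_{\partial S(t)}\Sigma n~,\quad
 J\vartheta''=\int_{\partial S(t)}(x-h)^\perp\cdot\Sigma n~.&
 \end{array}\right.
\end{equation}
Here $x^\perp=(-x_2,x_1)$, the unit normal $n$ points into the fluid, and
$\Sigma=2Du-p\,{\rm Id}$, where $Du$ is the symmetric part of $\nabla u$. We
always extend $u$ to $S(t)$ by the velocity of the solid. We write
$\omega=\curl u$ for the vorticity of the extended field, and $\rho$ for the
density, which equals $\rho_S$ in $S(t)$ and $1$ elsewhere.

Cumsille and Takahashi \cite{CT} proved that \eqref{FS} has a unique global
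strong solution whenever $u_0\in H^1(\R^2)^2$ is divergence-free and rigid on
$S_0$. The question we address is where the body goes: does friction confine
it to a bounded region, or does it travel infinitely far? V\'azquez and Zuazua
\cite{VZ} studied this for a one-dimensional model, and Munnier and Zuazua
\cite{MZ} for a ball in a fluid without pressure. For the true equations in
three dimensions, small solutions decay fast enough for the body to stop at a
finite distance, see \cite{EMT,MT}. Dimension two is the borderline case. For
a disk, Ervedoza, Hillairet, and Lacave \cite{EHL} showed that the velocity
$h'(t)$ in the {\it linearized} system is in general of exact order $1/t$.
For the nonlinear system the following is known. It was obtained in \cite{EHL}
for small data, and by Ferriere and Hillairet in general.

\begin{thm}\label{known} {\rm\cite{EHL,FH}}
Assume that $S_0$ is a disk and that $u_0\in L^2(\R^2)^2\cap L^q(\R^2)^2$ for
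some $q\in(1,2)$. Then $|h'(t)|=\OO(t^{-1/q})$ as $t\to\infty$.
\end{thm}

This bound stops short of the critical rate. As far as we know, the question
above has remained open for the nonlinear planar system, even for a disk.
Moreover, the proofs in \cite{EHL,FH} work in a frame that translates with the
body, and rely on the rotational symmetry of $S_0$.

A further difficulty appears when the circulation $\alpha=\int\omega\dd x$ is
not zero, since the kinetic energy is then infinite. The model flow in that
case is the Oseen vortex $\alpha\Theta$, with vorticity $\alpha\Xi$, where
\begin{equation}\label{Oseen}
 \Theta(x,t)=\frac{x^\perp}{2\pi|x|^2}\Bigl(1-e^{-|x|^2/(4t)}\Bigr)~,\qquad
 \Xi(x,t)=\frac1{4\pi t}\,e^{-|x|^2/(4t)}~.
\end{equation}
Without a body, it attracts all flows with integrable vorticity, by a theorem
of Gallay and Wayne \cite{GW2}. Outside a fixed obstacle, Gallay and Maekawa
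\cite{GM} proved its stability under large perturbations when $\alpha$ is
small. In the presence of a free disk, stability is proved in \cite{FH} when
both $\alpha$ and the perturbation are small.

Write $\Theta_1=\Theta(\cdot,1)$, and let $L^2(m)$ be the space with norm
$\|f\|_{(m)}=\|(1+|x|^2)^{m/2}f\|_{L^2(\R^2)}$. We consider divergence-free
initial data such that
\begin{equation}\label{data}
 u_0-\alpha\Theta_1\in H^1(\R^2)^2~,\qquad Du_0=0\hbox{ on }S_0~,\qquad
 \omega_0=\curl u_0\in L^2(m)\hbox{ for all }m~.
\end{equation}
If $\ell_0$ is the initial velocity of the centroid, we set
\begin{equation}\label{bdef}
 b=\int_{\R^2}x\,\omega_0(x)\dd x+(M-|S_0|)\,\ell_0^\perp~,\qquad I=-b^\perp~.
\end{equation}
The vector $I$ is the total impulse of the fluid and the solid.

We say that $(u,h,\vartheta)$ is a {\it weak solution} of \eqref{FS} if the
following holds. The functions $h,\vartheta$ are locally Lipschitz. The field
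$u$ is divergence-free, equals $h'+\vartheta'(x-h)^\perp$ on $S(t)$ for almost
all $t$, and $u-\alpha\Theta_1\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ for all
$T>0$. Finally,
\begin{equation}\label{weak}
 \int_{\R^2}\rho(0)u_0\cdot\varphi(0)\dd x+\int_0^\infty\!\!\int_{\R^2}
 \Bigl\{\rho u\cdot\bigl(\partial_t\varphi+(u\cdot\nabla)\varphi\bigr)
 -\nabla u:\nabla\varphi\Bigr\}\dd x\dd t=0
\end{equation}
for every compactly supported, divergence-free Lipschitz field $\varphi$ on
$\R^2\times[0,\infty)$ such that $D\varphi=0$ near $\{(x,t)\,|\,x\in S(t)\}$.
Our main result is:

\begin{thm}\label{main}
Let $\alpha\in\R$, let $u_0$ satisfy \eqref{data}, and let $(u,h,\vartheta)$
be any weak solution of \eqref{FS}. There exist $h_\infty\in\R^2$ and
$\vartheta_\infty\in\R$ such that, for every $\epsilon>0$,
\begin{align}\label{angle}
 \vartheta(t)&=\frac{\alpha}{8\pi}\log t+\vartheta_\infty
 +\OO(t^{-\frac12+\epsilon})~,\\ \label{position}
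 h(t)&=\left\{\begin{array}{ll}
 \dfrac{I}{8\pi}\log t+h_\infty+\OO(t^{-\frac12+\epsilon})
 &\hbox{if }\alpha=0~,\\[3mm]
 \dfrac b\alpha+\RR_{\vartheta(t)}h_\infty+\OO(t^{-\frac12+\epsilon})
 &\hbox{if }\alpha\neq0~,\end{array}\right.
\end{align}
as $t\to\infty$. Moreover,
\begin{equation}\label{fluid}
 \|u(t)-\alpha\Theta(t)+(b\cdot\nabla)\Theta(t)\|_{L^2(\R^2)}
 =\OO(t^{-1+\epsilon})~.
\end{equation}
\end{thm}

No smallness or symmetry is assumed. When $\alpha\neq0$, estimate
\eqref{fluid} says that $u$ is within $\OO(t^{-1+\epsilon})$ of the Oseen
vortex centered at $b/\alpha$. The body revolves about that point and,
asymptotically, always shows it the same side. We do not compute $h_\infty$,
which may vanish in symmetric situations. The localization required in
\eqref{data} is stronger than in Theorem~\ref{known}, but some assumption of
this kind is needed to define $b$.

Since Theorem~\ref{main} applies to all weak solutions, uniqueness plays no
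role here. Existence is covered by \cite{CT} if $\alpha=0$, and the general
case is reduced to that one in the Appendix:

\begin{prop}\label{exist}
For any $\alpha\in\R$ and any $u_0$ satisfying \eqref{data}, system \eqref{FS}
has a global weak solution.
\end{prop}

The question raised above thus has the following answer.

\begin{cor}\label{escape}
For initial data satisfying \eqref{data}, the body escapes to infinity if
$\alpha=0$ and $I\neq0$. In all other cases its trajectory is bounded.
\end{cor}

The proof is organized as follows. In Section~\ref{sec2} we compare $u$ with a
Navier-Stokes flow in the whole plane, after making that flow rigid near the
body. Similar modifications, and relative energy estimates based on them, are
used in the study of small bodies \cite{HI,BN}. In Section~\ref{sec3} we
deduce from \cite{GW2} the behavior of approximate orbits of the planar
vorticity equation, in the spirit of the asymptotic pseudotrajectories of
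\cite{BH}. Section~\ref{sec4} contains the key step, whose idea is due to
Gallay and Maekawa \cite{GM}. On a time interval $[0,T]$, one compares $u$ with
an Oseen vortex that already has age $T$. This costs an energy
$\OO(\log T)$, but keeps the Gronwall factor bounded whatever the value of
$\alpha$. In Section~\ref{sec5} we exploit this bound differently from
\cite{GM}. It allows us to approximate $u$ on $[T,2T]$ by a flow without a
body, with errors amplified by at most $\exp(C(\log T)^{2/3})$. A free body
perturbs such a flow only by a negative power of $T$, so the errors are
summable over dyadic times. This is why $\alpha$ need not be small.

We write $\|\cdot\|$ for the norm of $L^2(\R^2)$, and
$\nabla^\perp=(-\partial_2,\partial_1)$.

\section{The rigidified comparison flow}\label{sec2}

In this section $(u,h,\vartheta)$ is a weak solution with circulation
$\alpha$, and constants depend only on $S_0$ and $\rho_S$. We use the
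following form of the energy balance, which is justified in the Appendix.

\begin{lem}\label{energy}
Let $\Psi$ be divergence-free, with
$\Psi-\alpha\Theta_1\in W^{1,\infty}(t_0,t_1;H^3)$ and $D\Psi(t)=0$ on $S(t)$.
Then $v=u-\Psi$ belongs to $C^0([t_0,t_1];L^2)$, with $u(0)=u_0$ if $t_0=0$,
and
\begin{equation}\label{relen}
 \frac12\ddt\int\rho|v|^2\dd x+\int\nabla u:\nabla v\dd x
 =-\int\rho\bigl(\partial_t\Psi+(u\cdot\nabla)\Psi\bigr)\cdot v\dd x~.
\end{equation}
\end{lem}

By a {\it regular flow} we mean a solution $(U,P)$ of the Navier-Stokes
equations in all of $\R^2$ such that
$U-\alpha\Theta_1\in C^1([t_0,t_1];H^k)$ for every $k$. Divergence-free data
in this class generate a unique global regular flow \cite[Chapter~3]{MB}. We
denote $\Omega=\curl U$, and we measure the influence of the body on $U$ by
\begin{equation}\label{etadef}
 \eta(t)=|DU(h(t),t)|+\|\nabla^2U(t)\|_{W^{1,\infty}}
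 +\|\nabla U(t)\|_{H^3}\|\nabla U(t)\|_{W^{1,\infty}}~.
\end{equation}
It is essential that neither $U(h)$ nor $\Omega(h)$ enters linearly in $\eta$.

\begin{prop}\label{compare}
Let $U$ be a regular flow on $[t_0,t_1]$, let $T\ge\max(2,t_1-t_0)$, and set
\[
 \EE=\exp\Bigl(C\int_{t_0}^{t_1}(\|\nabla U\|_{L^4}+\eta)^{\frac43}\dd t\Bigr)
 \Bigl(\|(u-U)(t_0)\|^2+\sup_{[t_0,t_1]}\eta^2
 +\log T\int_{t_0}^{t_1}\eta^2\dd t\Bigr)~.
\]
If $C$ is large enough, then
\begin{align}\label{comp1}
 \sup_{[t_0,t_1]}\|u-U\|^2+\int_{t_0}^{t_1}\|\nabla(u-U)\|^2\dd t
 &\le C\EE~,\\ \label{comp2}
 \int_{t_0}^{t_1}\Bigl(|h'-U(h,t)|^2+|\vartheta'-\tfrac12\Omega(h,t)|^2\Bigr)
 \dd t&\le C\EE\log T~.
\end{align}
\end{prop}

\noindent{\bf Proof.} Let $g=\|\nabla U\|_{W^{1,\infty}}$ and
$\dot U=\partial_tU+(U\cdot\nabla)U=\Delta U-\nabla P$. We apply the bound
$\|\nabla\Delta^{-1}f\|_{L^\infty}^2\le C\|f\|_{L^1}\|f\|_{L^\infty}$ to
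$f=-\Delta P=\partial_iU_j\partial_jU_i$ and to its gradient. Together with
Sobolev's inequality, this gives
\begin{equation}\label{Udot}
 \|\dot U\|_{W^{1,\infty}}+g^2\le C\eta~.
\end{equation}

Choose $r$ with $S_0\subset B(0,r)$, and $\chi\in C_c^\infty(B(0,3r))$ equal
to $1$ on $B(0,2r)$. Define $\psi(y,t)$ by $\psi(0,t)=0$ and
\[
 \nabla^\perp\psi(y,t)=U(h+y,t)-U(h,t)-\tfrac12\Omega(h,t)\,y^\perp~.
\]
We set $Z(x,t)=\nabla^\perp(\chi\psi)(x-h,t)$, $\Psi=U-Z$, and $v=u-\Psi$.
The field $Z$ is supported in $B=B(h,3r)$, and Taylor's formula shows that
\begin{equation}\label{Zbd}
 \|Z\|_{W^{1,\infty}}\le C\bigl(|DU(h,t)|+\|\nabla^2U\|_{L^\infty}\bigr)
 \le C\min(\eta,g)~.
\end{equation}
On $B(h,2r)$ we have $\Psi=U(h,t)+\frac12\Omega(h,t)(x-h)^\perp$. Hence
Lemma~\ref{energy} applies, and by computing the $L^2$ norm of $v$ on $S(t)$
we find
\begin{equation}\label{slip}
 |h'-U(h,t)|+|\vartheta'-\tfrac12\Omega(h,t)|\le C\nu~,\qquad
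 \hbox{where}\quad\nu=\|v\|_{L^2(B)}~.
\end{equation}

To estimate the time derivative of $Z$, let
$N=\partial_tU+(h'\cdot\nabla)U=\dot U+((h'-U)\cdot\nabla)U$. On $B$ we have
$|h'-U|\le C(\nu+g)$, so that $|\nabla N|\le C\eta(1+\nu)$ by \eqref{Udot}.
Since
$\nabla^\perp\partial_t\psi=N(h+y)-N(h)-\frac12\curl N(h)\,y^\perp$, it follows
that $|(\partial_t+h'\cdot\nabla)Z|\le C\eta(1+\nu)$. We also have
$\|u-h'\|_{L^2(B)}\le C(\nu+g)$. As $u=U-Z+v$, we obtain
\[
 \partial_t\Psi+(u\cdot\nabla)\Psi=\dot U+(v\cdot\nabla)U-F~,
\]
where
$F=(Z\cdot\nabla)U+(\partial_t+h'\cdot\nabla)Z+((u-h')\cdot\nabla)Z$ is
supported in $B$ and satisfies $\|F\|\le C\eta(1+\nu)$.

The field $v$ is divergence-free in the whole plane, so
$\int(\dot U\cdot v+\nabla U:\nabla v)\dd x=0$. Therefore \eqref{relen}
becomes
\begin{align*}
 \frac12\ddt\int\rho|v|^2+\|\nabla v\|^2
 &=\int\nabla Z:\nabla v-(\rho_S-1)\int_{S(t)}\dot U\cdot v
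 +\int\rho\bigl(F-(v\cdot\nabla)U\bigr)\cdot v\\
 &\le C\eta\,(\|\nabla v\|+\nu)+C(\|\nabla U\|_{L^4}+\eta)\|v\|_{L^{8/3}}^2~.
\end{align*}
We now use the inequalities
\begin{equation}\label{logsob}
 \|v\|_{L^{8/3}}^2\le C\|v\|^{\frac32}\|\nabla v\|^{\frac12}~,\qquad
 \nu^2\le C\log T\,\bigl(\|\nabla v\|^2+T^{-1}\|v\|^2\bigr)~.
\end{equation}
For the second one, bound the frequencies $|k|\ge1$ of $v$ in $L^2$ and the
others in $L^\infty$, noting that
$\int_{|k|\le1}(|k|^2+T^{-1})^{-1}\dd k\le C\log T$. By Young's inequality,
\[
 \ddt\int\rho|v|^2+\|\nabla v\|^2\le
 C\Bigl(\frac1T+(\|\nabla U\|_{L^4}+\eta)^{\frac43}\Bigr)\|v\|^2
 +C\eta^2\log T~.
\]
Gronwall's lemma and \eqref{Zbd} give
$\sup\|v\|^2+\int\|\nabla v\|^2\dd t\le C\EE$. Then \eqref{comp1} follows from
\eqref{Zbd}, and \eqref{comp2} from \eqref{slip} and \eqref{logsob}. \QED

\section{Asymptotic behavior of approximate orbits}\label{sec3}

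This section concerns the vorticity equation
$\partial_t\Omega+U\cdot\nabla\Omega=\Delta\Omega$ in $\R^2$, with no body.
We first record how the standard smoothing estimates depend on the enstrophy.

\begin{lem}\label{smooth}
Let $U$ be a regular flow for $t\ge t_0$, with $\|\Omega(t_0)\|\le y$. Then
$\int_{t_0}^\infty\|\nabla U\|_{L^4}^4\dd t\le Cy^4$. For all $j\ge0$ and
$s>0$,
\[
 \|\nabla^j\Omega(t_0+s)\|\le\min\Bigl(C_j\,y\,(y+s^{-\frac12})^j\,,\,
 e^{C_jy^2s}\|\nabla^j\Omega(t_0)\|\Bigr)~.
\]
\end{lem}

\noindent{\bf Proof.} Let $Y_j=\|\nabla^j\Omega\|^2$. The first claim follows
from $Y_0'+2Y_1=0$ and $\|\nabla U\|_{L^4}^4\le CY_0Y_1$. By the
Gagliardo-Nirenberg inequality,
\[
 \|[\nabla^j,U\cdot\nabla]\Omega\|\le C_j\sum_{i<j}\|\nabla^{i+1}U\|_{L^4}
 \|\nabla^{j-i}\Omega\|_{L^4}\le C_j(Y_0Y_{j+1})^{\frac12}~,
\]
hence $Y_j'+Y_{j+1}\le C_jy^2Y_j$. This gives the exponential bound. On the
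interval of length $\delta=\min(s,y^{-2})$ ending at $t_0+s$, the Gronwall
factors are bounded, and induction on $j$ yields
$Y_j(t_0+s)\le C_j\delta^{-j}y^2$. \QED

\medskip
For $L\ge1$, define $(\Phi_Lw)(\xi)=L\,\Omega(\sqrt L\,\xi,L)$, where $\Omega$
is the solution with $\Omega(\cdot,1)=w$. This is the semiflow in self-similar
variables at time $\log L$. Let $G=\Xi(\cdot,1)$. We use the following results
of Gallay and Wayne \cite{GW1,GW2} and of Carlen and Loss \cite{CL}.

\smallskip\noindent
{\bf (A)} \cite[Sections 2 and 3]{GW2} For $m>1$, the map $\Phi_L$ is
continuous on $L^2(m)$, preserves the integral, and does not increase the
$L^1$ norm. For each $w\in L^2(m)$ one has $\Phi_Lw\to(\int w)G$ in $L^2(m)$
as $L\to\infty$.

\smallskip\noindent
{\bf (B)} \cite{CL} With a constant depending only on a bound for
$\|w\|_{L^1}$,
\[
 |\Omega(x,1+s)|\le\frac Cs\int_{\R^2}e^{-|x-x'|^2/(8s)}|w(x')|\dd x'~.
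\]

\noindent
{\bf (C)} \cite[Section 4]{GW2} For any $\alpha\in\R$, the linearization
$\TT_L$ of $\Phi_L$ at $\alpha G$ satisfies
$\TT_L\partial_iG=L^{-1/2}\partial_iG$. It preserves the subspace
$Y\subset L^2(4)$ of functions with zero integral and zero first moments, and
$\|\TT_Lz\|_{(4)}\le C_\mu L^{-\mu}\|z\|_{(4)}$ for all $z\in Y$ and $\mu<1$.

\smallskip
The semiflow is constructed in \cite{GW1} from an integral equation with a
bounded bilinear term. Consequently, for small $z$ and uniformly for bounded
$L$,
\begin{equation}\label{taylor}
 \|\Phi_L(\alpha G+z)-\alpha G-\TT_Lz\|_{(4)}\le C\|z\|_{(4)}^2~.
\end{equation}

From now on, $A_n\la B_n$ means that $A_n\le C_\epsilon2^{\epsilon n}B_n$ for
every $\epsilon>0$ and all large $n$. The constants may depend on all fixed
parameters, but not on $n$ or $t$.

\begin{prop}\label{orbit}
Let $\sigma\in\{\frac12,1\}$. Assume that $w_n\in L^2(5)$, that
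$\int w_n=\alpha$, and that for each $K\ge1$
\begin{equation}\label{pseudo}
 \|w_{n+K}-\Phi_{2^K}w_n\|_{(5)}\la2^{-\sigma n}~.
\end{equation}
Then $\|w_n-\alpha G\|_{(4)}\la2^{-n/2}$. If $\sigma=1$ and
$\beta_n=\int\xi\,w_n\dd\xi$, then also
\begin{equation}\label{second}
 \|w_n-\alpha G+\beta_n\cdot\nabla G\|_{(4)}\la2^{-n}~.
\end{equation}
\end{prop}

\noindent{\bf Proof.} The errors in \eqref{pseudo} with $K=1$ are summable in
$L^1$, so $(w_n)$ is bounded in $L^1$ by (A). Hence (B) gives, for $L\ge2$,
\[
 |\Phi_Lw_n(\xi)|\le C\int e^{-|\xi-L^{-1/2}x'|^2/8}|w_n(x')|\dd x'~.
\]
Using $|\xi|^5\le C|\xi-L^{-1/2}x'|^5+CL^{-5/2}|x'|^5$ and Young's inequality,
we get $\|\Phi_Lw_n\|_{(5)}\le C+CL^{-2}\|w_n\|_{(5)}$, with $C$ independent
of $L$ and $n$. Taking $L=2^K$ large in \eqref{pseudo}, we see that $(w_n)$ is
bounded in $L^2(5)$. By Lemma~\ref{smooth} the sequence $(\Phi_2w_n)$ is
bounded in $H^1\cap L^2(5)$, hence relatively compact in $L^2(4)$. So a
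subsequence of $(w_n)$ converges in $L^2(4)$ to some $w_*$ with integral
$\alpha$. By \eqref{pseudo}, each $\Phi_{2^K}w_*$ is again a limit point of
$(w_n)$. In view of (A), the zero-mean functions $z_n=w_n-\alpha G$ thus
satisfy $\liminf\|z_n\|_{(4)}=0$.

Fix $\mu\in(0,\frac12)$. By (C), we can choose $L=2^K$ such that $\TT_L$ has
norm at most $\frac14L^{-\mu}$ on zero-mean functions. By \eqref{taylor} and
\eqref{pseudo}, there is $\delta>0$ such that
\begin{equation}\label{iter}
 \|z_{n+K}\|_{(4)}\le\tfrac12L^{-\mu}\|z_n\|_{(4)}+C2^{-\mu n}
\end{equation}
whenever $\|z_n\|_{(4)}\le\delta$. Take $n_0$ with
$\|z_{n_0}\|_{(4)}\le\delta$ and $C2^{-\mu n_0}\le\delta/2$. Then
\eqref{iter} can be iterated, and $2^{\mu n}\|z_n\|_{(4)}$ is bounded for
$n\in n_0+K\mathbb N$. The other indices are reached using \eqref{taylor} and
\eqref{pseudo}. This proves the first claim.

If $\sigma=1$, let $z_n'=z_n+\beta_n\cdot\nabla G$ be the projection of $z_n$
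onto $Y$. By (C), \eqref{taylor}, \eqref{pseudo} and the first claim,
$\|z'_{n+K}-\TT_{2^K}z_n'\|_{(4)}\la2^{-n}$. Given $\mu\in(0,1)$, the sequence
$(z_n')$ therefore satisfies \eqref{iter} for a suitable $K$, and
\eqref{second} follows. \QED

\section{Logarithmic growth of the energy}\label{sec4}

We now fix a weak solution with initial data \eqref{data}, on which all
constants may depend. A direct energy estimate for $u-\alpha\Theta(t+1)$
allows growth like $t^{C|\alpha|}$, which would be useless in
Section~\ref{sec5}. As in \cite[Section~4]{GM}, we let the reference vortex
depend on the final time.

\begin{prop}\label{logbound}
For all $T\ge2$,
\begin{gather}\label{log1}
 \sup_{0\le t\le T}\|u(t)-\alpha\Theta(t+T)\|^2+\int_0^T\|\nabla u\|^2\dd t
 \le C\log T~,\\ \label{log2}
 \int_0^T\|u\|_{L^4}^4\dd t\le C(\log T)^2~,\qquad
 \sup_{0\le t\le T}|h(t)|\le C\sqrt T\log T~.
\end{gather}
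\end{prop}

\noindent{\bf Proof.} Apply Proposition~\ref{compare} on $[0,T]$ with
$U(t)=\alpha\Theta(t+T)$. By scaling, $\|\nabla U\|_{L^4}\le CT^{-3/4}$ and
$\eta\le CT^{-1}$. The exponential factor in $\EE$ is therefore bounded
independently of $T$. On the other hand,
\[
 \|\Theta(T)-\Theta_1\|^2=\frac1{2\pi}\int_0^\infty
 \Bigl(e^{-s^2/(4T)}-e^{-s^2/4}\Bigr)^2\frac{{\rm d}s}s
 =\frac1{4\pi}\log\frac{(1+T)^2}{4T}~,
\]
so that $\EE\le C\log T$. Since $\|\nabla U\|^2\le C/T$, estimate \eqref{comp1}
gives \eqref{log1}. The first bound in \eqref{log2} follows from
$\|u-U\|_{L^4}^4\le C\|u-U\|^2\|\nabla(u-U)\|^2$ and $\|U\|_{L^4}^4\le C/T$.
The second one follows from \eqref{comp2} and $|U|\le CT^{-1/2}$. \QED

\medskip
As a consequence, the vorticity spreads at most diffusively, up to logarithmic
factors.

\begin{lem}\label{moments}
Let $T\ge2$, and let $t\in[0,T]$ be such that $\omega(t)\in L^2$. For every
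integer $k\ge1$,
\begin{equation}\label{mom}
 \||x|^k\omega(t)\|\le C_k(\sqrt T\log T)^k
 \Bigl(\|\omega(t)\|+(T^{-1}\log T)^{\frac12}\Bigr)~.
\end{equation}
Moreover,
\begin{equation}\label{cons}
 \int\omega(t)\dd x=\alpha~,\qquad
 \int x\,\omega(t)\dd x+(M-|S_0|)\,h'(t)^\perp=b~.
\end{equation}
\end{lem}

\noindent{\bf Proof.} By \eqref{log2} we can take $R=C_0\sqrt T\log T$, with
$C_0\ge2$, such that the body stays in $B(0,R/2)$ up to time $T$. Outside that
ball, \eqref{weak} gives $\partial_t\omega+\div(u\omega)=\Delta\omega$. Let
$\zeta$ be smooth, with $\zeta=0$ for $|x|\le2R/3$ and $\zeta=1$ for
$|x|\ge R$. Then $\zeta\omega\in L^2_{t,x}$ solves the same linear equation,
with initial data in $L^2$ and a source in $L^{4/3}_{t,x}+L^2_tH^{-1}$. As
$u\in L^4_{t,x}$ is divergence-free, this problem has a solution in
$C^0_tL^2\cap L^2_tH^1$. Uniqueness holds in $L^2_{t,x}$ by duality, because
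the adjoint problem with a source in $L^2_{t,x}$ is solvable in
$L^2_tH^2\cap H^1_tL^2$. Energy estimates for $\omega$ are thus justified in
the region $|x|\ge R$.

For $A\ge1$, let $\phi=\min\{A,(|x|/R-1)_+^k\}$. Then
$|\nabla\phi|\le k(1+\phi)/R$, and
\[
 \frac12\ddt\|\phi\omega\|^2+\|\nabla(\phi\omega)\|^2
 =\|\omega\nabla\phi\|^2+\int\omega^2\phi\,u\cdot\nabla\phi\dd x~.
\]
The last integral is at most
\[
 \|u\|_{L^4}\|\phi\omega\|_{L^4}\|\omega\nabla\phi\|
 \le\frac1T\bigl(\|\phi\omega\|+\|\omega\|\bigr)^2
 +\frac{CT}{R^2}\|u\|_{L^4}^2\|\phi\omega\|\,\|\nabla(\phi\omega)\|~.
\]
Since $R^2\ge T$, we arrive at
\begin{equation}\label{weighted}
 \ddt\|\phi\omega\|^2\le C\Bigl(\frac1T+\frac{T^2}{R^4}\|u\|_{L^4}^4\Bigr)
 \|\phi\omega\|^2+\frac CT\|\omega\|^2~.
\end{equation}
The Gronwall factor on $[0,T]$ is bounded by \eqref{log2}, and
$\|\phi\omega_0\|\le CR^{-k}$. Hence $\|\phi\omega(t)\|^2\le CT^{-1}\log T$ by
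\eqref{log1}. We let $A\to\infty$ and use $|x|^k\le(2R)^k(1+\phi)$ to obtain
\eqref{mom}.

The first identity in \eqref{cons} holds because $\omega(t)-\alpha G$ is
integrable and is the curl of an $L^2$ field. For the second one, note that
$h'(t)$ is the mean of $u(t)$ over $S(t)$, hence is continuous by
Lemma~\ref{energy}. Given $e\in\R^2$ and a large $\lambda$, we test the
equation with $\varphi=\nabla^\perp(\chi(x/\lambda)\,e\cdot x)$, which equals
$e^\perp$ near the body. We have
\[
 \int\rho u\cdot\varphi\dd x=-e\cdot\Bigl(\int\chi(x/\lambda)\,x\,\omega\dd x
 +(M-|S_0|)\,h'^\perp\Bigr)~.
\]
By \eqref{weak}, the time derivative of this quantity is
$\int u\cdot((u\cdot\nabla)\varphi+\Delta\varphi)\dd x$. This is
$\OO(1/\lambda)$, because $u$ is bounded in $L^2$ on the annulus
$2r\lambda\le|x|\le3r\lambda$. It remains to let $\lambda\to\infty$. \QED

\section{Estimate for the trajectory of the body}\label{sec5}

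Throughout this section $n$ is a large integer and $T=2^n$. Choose
$t_n\in[T/4,T/2]$ such that
\begin{equation}\label{dn}
 d_n^2:=\|\nabla(u-\alpha\Theta)(t_n)\|^2\le\frac4T\int_{T/4}^{T/2}
 \|\nabla(u-\alpha\Theta)\|^2\dd t~.
\end{equation}
By \eqref{log1}, we have $d_n^2\le Cn/T$. Let $U_n$ be the regular flow for
$t\ge t_n$ with
\[
 U_n(t_n)=\alpha\Theta(t_n)+e^{\Delta}\bigl(u(t_n)-\alpha\Theta(t_n)\bigr)~,
\]
and let $\Omega_n$ be its vorticity. Then $\|(u-U_n)(t_n)\|\le d_n$, and
$\|\nabla^j\Omega_n(t_n)\|\le C_j(n/T)^{1/2}$ for all $j\ge0$. For $t\ge T$ we
set
\[
 W_n(\xi,t)=t\,\Omega_n(\sqrt t\,\xi,t)~,\qquad w_n=W_n(\cdot,T)~,\qquad
 \hbox{so that}\quad W_n(t)=\Phi_{t/T}w_n~.
\]
By Lemma~\ref{moments}, $w_n$ lies in every $L^2(m)$ and has integral
$\alpha$.

Fix an arbitrary $L\ge2$. Let $I_n=[t_n,LT]$ and
$\kappa(t)=(1+t-t_n)^{-1/2}$. On $I_n$ we have $cT^{-1/2}\le\kappa\le1$, and
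$\int_{I_n}\kappa^2\dd t\la1$. Lemma~\ref{smooth} with $y=C(n/T)^{1/2}$ and
Agmon's inequality give, for $t\in I_n$ and $j\ge0$,
\begin{equation}\label{Unbd}
 \|\nabla^j\Omega_n\|\la T^{-\frac12}\kappa^j~,\qquad
 \|\nabla^{j+1}U_n\|_{L^\infty}\la T^{-\frac12}\kappa^{j+1}~.
\end{equation}
The first assertion of Lemma~\ref{smooth} and H\"older's inequality also yield
\begin{equation}\label{key}
 \int_{I_n}\|\nabla U_n\|_{L^4}^{\frac43}\dd t\le C(Ty^2)^{\frac23}
 \le Cn^{\frac23}~.
\end{equation}
This is where the logarithmic bound is decisive, since $\exp(Cn^{2/3})\la1$.

We shall use the following interpolation principle. If
$\|z_n\|_{H^j}+\|z_n\|_{(j)}\la1$ for all $j$, then
\begin{equation}\label{interp}
 \|z_n\|_{H^{-1}}\la T^{-\sigma}\quad\hbox{implies}\quad
 \|z_n\|_{H^j}+\|z_n\|_{(j)}\la T^{-\sigma}\quad\hbox{for all }j~.
\end{equation}
Indeed, one interpolates $H^j$ between $H^{-1}$ and $H^k$, then $L^2(j)$
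between $L^2$ and $L^2(k)$, with $k$ as large as we wish.

\begin{prop}\label{shadow}
Let $\sigma\in\{\frac12,1\}$, and assume that for every $L\ge2$
\begin{equation}\label{hyp}
 d_n\la T^{-\sigma}~,\qquad
 |DU_n(h,t)|+\|\nabla^2U_n\|_{W^{1,\infty}}\la T^{-\sigma}\kappa
 \quad\hbox{on }I_n~.
\end{equation}
Then $(w_n)$ satisfies \eqref{pseudo}, and
\begin{gather}\label{sh1}
 \sup_{I_n}\|u-U_n\|^2+\int_{I_n}\|\nabla(u-U_n)\|^2\dd t\la T^{-2\sigma}~,\\
 \label{sh2}
 \int_{I_n}\Bigl(|h'-U_n(h,t)|^2+|\vartheta'-\tfrac12\Omega_n(h,t)|^2\Bigr)
 \dd t\la T^{-2\sigma}~,\\ \label{sh3}
 \|W_n(t)\|_{H^j}+\|W_n(t)\|_{(j)}\la1~,\qquad T\le t\le LT~,\quad j\ge0~.
\end{gather}
\end{prop}

\noindent{\bf Proof.} We apply Proposition~\ref{compare} to $U_n$ on $I_n$. By
\eqref{Unbd}, the last term in \eqref{etadef} is $\la T^{-1}\kappa$. Thus
$\eta\la T^{-\sigma}\kappa$, so that $\int_{I_n}\eta^2\la T^{-2\sigma}$ and
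$\int_{I_n}\eta^{4/3}\la T^{-1/3}$. With \eqref{key}, this gives
$\EE\la T^{-2\sigma}$, hence \eqref{sh1} and \eqref{sh2}.

The Sobolev bound in \eqref{sh3} is a rescaled form of \eqref{Unbd}. For the
weighted bound, observe that $\|\Omega_n\|^2\le Cn/T$ on $I_n$, and that
$\|U_n(t)-\alpha\Theta(t+LT)\|^2\le Cn$ by \eqref{log1} and \eqref{sh1}.
Therefore $\int_{I_n}\|U_n\|_{L^4}^4\dd t\le Cn^2$. Inequality
\eqref{weighted} also holds for $(U_n,\Omega_n)$, and its Gronwall factor on
$I_n$ is bounded. By \eqref{mom} we have $\|\phi\Omega_n(t_n)\|\la T^{-1/2}$.
It follows that $\||x|^k\Omega_n\|\la T^{(k-1)/2}$ on $I_n$ for every $k$,
which completes the proof of \eqref{sh3}.

Finally, take $L=2^K$. The difference $w_{n+K}-\Phi_Lw_n$ is the rescaled
vorticity of $(U_{n+K}-U_n)(LT)$. The $L^2$ norm of this velocity field is
scale invariant, and it is $\la T^{-\sigma}$ by \eqref{sh1} for the indices $n$
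and $n+K$. Hence \eqref{pseudo} follows from \eqref{sh3} and \eqref{interp}.
\QED

\bigskip\noindent{\bf Proof of Theorem~\ref{main}.} We apply
Proposition~\ref{shadow} twice. The first application shows that the body
stays near the center of the vortex, where the strain vanishes. This makes
the second one possible.

\medskip\noindent{\bf 1.} By \eqref{dn} and \eqref{Unbd}, assumption
\eqref{hyp} holds with $\sigma=\frac12$. Propositions~\ref{shadow} and
\ref{orbit}, together with \eqref{taylor}, show that
$\|W_n(t)-\alpha G\|_{(4)}\la T^{-1/2}$ for $t\in[T,2T]$. By \eqref{interp} the
same bound holds in $H^2$. If $z$ has zero mean, the associated velocity field
is bounded in $L^2\cap L^\infty$ by $C(\|z\|_{(4)}+\|z\|_{H^2})$. In the
original variables we thus have, on $[T,2T]$,
\[
 \|U_n-\alpha\Theta\|+T^{\frac12}\|\nabla(U_n-\alpha\Theta)\|
 +T^{\frac12}\|U_n-\alpha\Theta\|_{L^\infty}\la T^{-\frac12}~.
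\]
Combining this with \eqref{sh1} and \eqref{sh2}, we obtain
\begin{equation}\label{first}
 \sup_{[T,2T]}\|u-\alpha\Theta\|^2+\int_T^{2T}\Bigl(
 \|\nabla(u-\alpha\Theta)\|^2+|h'-\alpha\Theta(h,t)|^2\Bigr)\dd t\la T^{-1}~.
\end{equation}
Since $\Theta(h,t)$ is orthogonal to $h$, the variation of $|h|$ over $[T,2T]$
is $\la1$. Summing over dyadic intervals, we conclude that
\begin{equation}\label{hbd}
 |h(t)|=\OO(t^\epsilon)\quad\hbox{for every }\epsilon>0~.
\end{equation}

\noindent{\bf 2.} We next verify \eqref{hyp} with $\sigma=1$. By \eqref{dn}
and \eqref{first}, we have $d_n\la T^{-1}$. Let $\tilde U=U_n-\alpha\Theta$
and $\tilde\Omega=\Omega_n-\alpha\Xi$. Then $\|\tilde U\|\la T^{-1/2}$ on
$I_n$ by \eqref{sh1} and \eqref{first}, and
\[
 \partial_t\tilde\Omega+U_n\cdot\nabla\tilde\Omega-\Delta\tilde\Omega
 =-\alpha\div(\Xi\,\tilde U)~.
\]
The energy estimate for this equation gives
$\|\tilde\Omega\|^2\le d_n^2+C\int_{I_n}t^{-2}\|\tilde U\|^2\dd t\la T^{-2}$
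on $I_n$. Moreover $\|\nabla^k\tilde\Omega\|\la T^{-1/2}\kappa^k$ by
\eqref{Unbd}. For $1\le j<k$ we therefore have
\[
 \|\nabla^j\tilde U\|_{L^\infty}\le C\|\tilde\Omega\|^{1-\frac jk}
 \|\nabla^k\tilde\Omega\|^{\frac jk}\la T^{-1+\frac j{2k}}\kappa^j~.
\]
As $k$ is arbitrary, $\|\nabla^j\tilde U\|_{L^\infty}\la T^{-1}\kappa$ for
$j=1,2,3$. On the other hand, $D\Theta(0,t)=0$ and
$\|\nabla^2\Theta\|_{W^{1,\infty}}\le CT^{-3/2}\le CT^{-1}\kappa$ on $I_n$.
Hence $|D\Theta(h,t)|\la T^{-1}\kappa$ by \eqref{hbd}. This proves \eqref{hyp}
with $\sigma=1$. In particular \eqref{second} holds, as do \eqref{sh1} and
\eqref{sh2} with $\sigma=1$.

\medskip\noindent{\bf 3.} The first moments of the vorticity are preserved by
$e^\Delta$ and by the flow in the whole plane. By \eqref{cons},
\[
 \beta_n=T^{-\frac12}\bigl(b-(M-|S_0|)\,h'(t_n)^\perp\bigr)~.
\]
Here $|h'(t_n)|\le C\|(u-\alpha\Theta)(t_n)\|+CT^{-1/2}\la T^{-1/2}$ by
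\eqref{first}. Using \eqref{second}, \eqref{taylor} and (C), we deduce that
\[
 \|W_n(t)-\alpha G+t^{-\frac12}b\cdot\nabla G\|_{(4)}\la T^{-1}~,\qquad
 T\le t\le2T~.
\]
Set $U_*=\alpha\Theta-(b\cdot\nabla)\Theta$. Arguing as in Step~1, we find on
$[T,2T]$
\begin{equation}\label{Ustar}
 \|U_n-U_*\|+T^{\frac12}\|U_n-U_*\|_{L^\infty}
 +T\|\Omega_n-\curl U_*\|_{L^\infty}\la T^{-1}~.
\end{equation}
Together with \eqref{sh1}, this gives \eqref{fluid}.

Expanding \eqref{Oseen} near $x=0$ and using \eqref{hbd}, we have
\[
 U_*(h,t)=\frac{(\alpha h-b)^\perp}{8\pi t}+\OO(t^{-2+\epsilon})~,\qquad
 \frac12\curl U_*(h,t)=\frac{\alpha}{8\pi t}+\OO(t^{-2+\epsilon})~.
\]
Thus \eqref{sh2} and \eqref{Ustar} yield the asymptotic law of motion
\begin{equation}\label{law}
 \int_T^{2T}\Bigl(\Bigl|h'-\frac{(\alpha h-b)^\perp}{8\pi t}\Bigr|^2
 +\Bigl|\vartheta'-\frac{\alpha}{8\pi t}\Bigr|^2\Bigr)\dd t\la T^{-2}~.
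\end{equation}
By the Cauchy-Schwarz inequality and dyadic summation, both differences in
\eqref{law} are $\OO(t^{-1/2+\epsilon})$ in $L^1(t,\infty)$. This proves
\eqref{angle}, and also \eqref{position} if $\alpha=0$. If $\alpha\neq0$, let
\[
 a(t)=\RR_{-\frac{\alpha}{8\pi}\log t}\Bigl(h(t)-\frac b\alpha\Bigr)~,\qquad
 \hbox{so that}\quad|a'(t)|=\Bigl|h'-\frac{(\alpha h-b)^\perp}{8\pi t}\Bigr|~.
\]
Then $a(t)=a_\infty+\OO(t^{-1/2+\epsilon})$, and \eqref{position} follows from
\eqref{angle} with $h_\infty=\RR_{-\vartheta_\infty}a_\infty$. This proves
Theorem~\ref{main}, and Corollary~\ref{escape} is an immediate consequence of
\eqref{position}. \QED

\section{Appendix: Proof of Lemma~\ref{energy} and Proposition~\ref{exist}}

We fix the position of the body by a local change of variables, as in
\cite{IW,CT}. See \cite{Br} for a related proof of the energy equality in a
bounded domain.

Let $V$ be the space of divergence-free fields in $H^1(\R^2)^2$ that are rigid
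on $S_0$, and let $H$ be its closure in $L^2$. The smooth, compactly supported
elements of $V$ that are rigid near $S_0$ form a dense subspace $V_c$. To see
this, subtract from a given field an element of $V_c$ with the same rigid
motion, and use the density of solenoidal test fields in the exterior domain
\cite[Chapter~III]{Ga}. Given a weak solution, let $X_t$ be the flow of
\[
 \Lambda=\nabla^\perp\Bigl[\chi(x-h)\Bigl(\tfrac12\vartheta'|x-h|^2
 -h'^\perp\cdot(x-h)\Bigr)\Bigr]~.
\]
The maps $X_t$ preserve area, are smooth in $x$ and Lipschitz in $t$, and
coincide near $S_0$ with the motion of the body. On bounded time intervals
they equal the identity outside a fixed ball. Hence
$A_t\phi=((\nabla X_t)\phi)\circ X_t^{-1}$ maps $V$ isomorphically onto the
corresponding space for $S(t)$, and $\varphi=A_t\phi$ satisfies
$\partial_t\varphi+(\Lambda\cdot\nabla)\varphi=(\varphi\cdot\nabla)\Lambda$.
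Define $\KK(t)$ on $H$ by
\[
 \langle\KK(t)\phi,\tilde\phi\rangle=\int\rho\,A_t\phi\cdot A_t\tilde\phi\dd x
 =\int\rho(0)\,(\nabla X_t)\phi\cdot(\nabla X_t)\tilde\phi\dd x~.
\]
These operators are selfadjoint. On bounded time intervals, they are uniformly
positive and Lipschitz in $t$.

\medskip\noindent{\bf Proof of Lemma~\ref{energy}.} Let
$\tilde v=A_t^{-1}v\in L^\infty_tH\cap L^2_tV$. Take $\phi\in V_c$ and
$\varphi=A_t\phi$. From \eqref{weak} and $\partial_t\rho+\div(\rho u)=0$ we
obtain
\begin{align}\nonumber
 \ddt\langle\KK\tilde v,\phi\rangle
 &=\int\rho v\cdot\bigl(((u-\Lambda)\cdot\nabla)\varphi
 +(\varphi\cdot\nabla)\Lambda\bigr)\dd x-\int\nabla u:\nabla\varphi\dd x\\
 \label{pulled}
 &\quad-\int\rho\bigl(\partial_t\Psi+(u\cdot\nabla)\Psi\bigr)\cdot\varphi\dd x
 ~=:~\langle f,\phi\rangle~.
\end{align}
The right-hand side is at most
$C(1+\|v\|_{L^4}^2+\|\nabla u\|)\|\phi\|_{H^1}$, so that
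$(\KK\tilde v)'=f\in L^2_tV'$.

We now repeat the classical argument of Lions and Magenes. Extend $\tilde v$
and $\KK$ by even reflection at the endpoints, and denote mollification in time
by a subscript $\delta$. By Friedrichs' commutator lemma,
$(\KK\tilde v_\delta)'-f_\delta\to0$ in $L^2_tH$. For smooth $z$ one has
$\frac12\langle\KK z,z\rangle'=\langle(\KK z)',z\rangle
-\frac12\langle\KK'z,z\rangle$. Applied to
$z=\tilde v_\delta-\tilde v_{\delta'}$, this identity shows that
$\tilde v\in C^0([t_0,t_1];H)$. Applied to $z=\tilde v_\delta$, it gives in the
limit
\[
 \frac12\ddt\int\rho|v|^2\dd x=\langle f,\tilde v\rangle
 -\int\rho v\cdot(v\cdot\nabla)\Lambda\dd x~.
\]
Since $u=\Lambda$ on $S(t)$, the field $\rho(u-\Lambda)=u-\Lambda$ is
divergence-free. The transport term in $\langle f,\tilde v\rangle$ therefore
vanishes, and we obtain \eqref{relen}. If $t_0=0$, then \eqref{weak} shows that
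$v(0)=u_0-\Psi(0)$, since both fields belong to $H$. \QED

\medskip\noindent{\bf Proof of Proposition~\ref{exist}.} For $k\ge1$, let
$u_0^k$ be obtained by subtracting from $u_0$ the field
$\alpha\Theta(\cdot,k)$, made rigid near $S_0$ as in the proof of
Proposition~\ref{compare}. Then $u_0^k\in V$, and $u_0^k-u_0\to0$ uniformly.
By \cite{CT}, there is a global strong solution $(u^k,h^k,\vartheta^k)$ with
initial data $u_0^k$. It is a weak solution with zero circulation.

The radial flow $U^k(t)=\alpha\Theta(t+1)-\alpha\Theta(t+k)$ is regular, has
zero circulation, and $\|u_0^k-U^k(0)\|$ is bounded. Fix $T\ge2$. By
Proposition~\ref{compare}, the sequence $u^k-U^k$ is bounded in
$L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$. In particular $h^k$ and $\vartheta^k$ are
uniformly Lipschitz on $[0,T]$. After extracting a subsequence, they converge
uniformly, and so do the maps $X_t^k$ and their spatial derivatives. Hence
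$\KK^k(t)$ converges in norm to a positive invertible operator.

Let $\Psi^k$ be the rigidified version of $U^k$, and let $v^k=u^k-\Psi^k$. The
right-hand side of \eqref{pulled} is bounded in $L^2(0,T;V')$ uniformly in $k$.
The functions $\langle\KK^k\tilde v^k,\phi\rangle$ are thus equicontinuous for
each $\phi\in V$. Along a further subsequence, $\tilde v^k(t)$ and hence
$v^k(t)$ converge weakly in $L^2$ for every $t\in[0,T]$. Combined with the
bound in $L^2(0,T;H^1)$, this gives strong convergence in
$L^2(0,T;L^2_{\rm loc})$. Since $\Psi^k$ converges uniformly, $u^k$ also
converges in $L^2(0,T;L^2_{\rm loc})$.

A diagonal extraction yields a limit $(u,h,\vartheta)$ defined for all times.
It has the required regularity, and $u=h'+\vartheta'(x-h)^\perp$ on $S(t)$. A
test field for the limit is a test field for $(u^k,h^k,\vartheta^k)$ when $k$
is large, and $\rho^k\to\rho$ almost everywhere. We can therefore pass to the
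limit in \eqref{weak}. \QED

\end{document}
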